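\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\pp{\mathfrak p}
\def\I{\mathcal I}
\def\Z{\mathcal Z}
\def\K{\mathcal K}
\def\E{\mathcal E}
\def\R{\mathbb R}

\begin{document}

\title[Summability of Matrix Integrals]{Borel Summability of the Genus Expansion of Matrix Integrals for Every $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $1/N$ expansion of a one-matrix integral with arbitrary polynomial potential is Borel summable for every Dyson index $\beta>0$, when the 't~Hooft coupling is small. Summability holds in all but finitely many directions, which are read off from the critical values of the potential. The sum equals the integral exactly at every finite $N$. In particular, the sums over orientable and non-orientable surfaces attached to the orthogonal and symplectic ensembles determine those integrals. As an application, the formal duality $N\to-2N$ becomes an analytic continuation: for the quartic potential, the two free energies are values of one holomorphic function of $N$. The proof combines a dissipative estimate for the loop equations with an interpolation from finite gases of eigenvalues and holes.
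\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to show that the topological expansion of a matrix integral determines the integral itself, at every matrix size and for every Dyson index $\beta$.

't~Hooft \cite{tH} arranged the Feynman graphs of a matrix theory by the surfaces on which they are drawn. Mulase and Waldron \cite{MW} carried this out for quaternionic matrices, and found that the orthogonal and symplectic series are exchanged by $N\to-2N$. They asked whether the expansion exists for other $\beta$, what the minus sign means, and whether an odd orthogonal size has a symplectic partner. La~Croix \cite{LaC} constructed the expansion for all $\beta$; see also \cite{CD}. But the sum over topologies diverges, so these are statements about formal series. Does the series determine a function of $N$, and is that function the integral?

The series is asymptotic to the integral in the one-cut regime \cite{BG}, and for $\beta=2$ its terms grow at most like $(2g)!$ \cite{BEG}. Neither fact controls exponentially small terms. Borel summability in the coupling constant is known for the quartic model \cite{GK}, and summability in $1/N$ is known for vector models \cite{FGPV}. The latter paper names the obstacle for matrices: one lacks a representation in which $N$ is merely a parameter. Physicists have a detailed conjectural picture \cite{CSV,MSS,KRSST}. The closest rigorous results we know use exact WKB analysis of Painlev\'e equations \cite{AMNO,P6}. They belong to the integrable case $\beta=2$ and to particular spectral curves.

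Put $\alpha=\beta/2$, and write the genus expansion as $\alpha\hbar^{-2}\sum_nF_n(t)\hbar^n$ with $t=N\hbar$. We prove that
\begin{equation}\label{intro}
\log Z_N=\frac{\alpha N^3}{t^3}\int_0^{e^{i\theta}\infty}e^{-N\zeta/t}\,B(t,\zeta)\,d\zeta\,,\qquad
B(t,\zeta)=\sum_{n\ge0}F_n(t)\frac{\zeta^n}{n!}\,,
\end{equation}
for all $N\ge1$, all $\alpha>0$ and small $t>0$. Here $|\theta|<\pi/2$, the line $e^{i\theta}\R$ avoids the nonzero critical values of the potential, and $Z_N$ is the integral over the corresponding steepest descent contour. The precise statement is Theorem~\ref{main}.

The proof uses no determinantal or Pfaffian structure. For a special potential on the unit disc, the loop equations contain a dissipative operator, which can be inverted for complex $N$. A conformal map carries this model to any given one, at the price of a Jacobian. Its expansion is controlled by the dissipative estimate up to order $\hbar^{-2}$. Beyond that order we use the positivity of Coulomb energy. This is available when $N=n-m/\alpha$, where the model is a finite gas of $n$ eigenvalues and $m$ holes, and we interpolate from those values.

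Several ingredients are borrowed. Two-species integrals go back to \cite{DF}; see \cite{SV,FHV} for the related operators and Gaussian integrals, and \cite{MSS} for holes as ``anti-eigenvalues''. The scalar product in Section~\ref{reference} is that of Jack polynomials \cite{St}. Centering a Jacobian at the planar solution follows \cite{Sh}, and smearing charges is Onsager's device \cite{On}.

Section~\ref{integrals} fixes notation. Section~\ref{summation} states the theorem and reduces it to the construction of one bounded holomorphic function. That construction occupies Sections~\ref{gas}--\ref{general}. The duality is treated in Section~\ref{duality}, and two computations are left to the Appendices.

\section{Matrix Integrals}\label{integrals}

Fix $\alpha>0$ and a complex polynomial $V(x)=x^2/2-\sum_{j\ge3}\kappa_jx^j/j$. Write $z=1/\hbar$ and
\begin{equation}\label{Z}
Z_N(\hbar)=\frac{\int_{\R^N}\prod_{a<b}|x_a-x_b|^{2\alpha}\,e^{-\alpha z\sum V(x_a)}\,dx}
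{\int_{\R^N}\prod_{a<b}|x_a-x_b|^{2\alpha}\,e^{-\alpha z\sum x_a^2/2}\,dx}\,.
\end{equation}
For $\alpha=\frac12,1,2$ this is the integral over real, complex or quaternionic self-adjoint matrices. Whether or not it converges, it has a formal expansion in $\mathbb C[N][[\hbar]]$. With $t=N\hbar$,
\begin{equation}\label{series}
\frac{\hbar^2}{\alpha}\log Z_N=\sum_{n\ge0}F_n(t)\hbar^n\,,\qquad |F_n(t)|\le C^{n+1}n!\quad(|t|<t_1)\,,
\end{equation}
for some $t_1,C>0$. This is proved in Appendix~\ref{gevrey}. For $\alpha=\frac12$, $F_n$ is twice the sum of $t^{f_\Gamma}\prod_j\kappa_j^{v_\Gamma^{(j)}}/|{\rm Aut}\,\Gamma|$ over connected M\"obius graphs of Euler characteristic $2-n$, in the notation of \cite{MW}. For $\alpha=1$ one keeps the orientable graphs, and for $\alpha=2$ one multiplies by $(-\frac12)^n$.

For points $w_a$ put $p(f)=\sum_af(w_a)$ and $p_j=p(w^j)$. Set
\[
\nabla g(w,w')=\frac{g(w)-g(w')}{w-w'}\,,\qquad D=D(N)=\tfrac12\big(\alpha N^2+(1-\alpha)N\big)\,.
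\]
The \emph{loop equations} say that, for holomorphic $g$, the expression
\begin{equation}\label{ward}
\mathcal W_gF=\big[\alpha\,(p\otimes p)(\nabla g)+(1-\alpha)\,p(g')\big]F+\sum_{j\ge1}j\,p(gw^{j-1})\frac{\partial F}{\partial p_j}
\end{equation}
integrates to zero against the Vandermonde factor. A change of variables $x=x(w)$ produces the Jacobian
\begin{equation}\label{jac}
J_x=\exp\big[\alpha\,(p\otimes p)(K)+(1-\alpha)\,p(\log x')\big]\,,\qquad K=\log\nabla x\,.
\end{equation}

Call $\theta$ \emph{regular} if the line $e^{i\theta}\R$ contains no nonzero critical value of $V$. Let $\Sigma$ be a simply connected domain containing $0$ and no nonzero critical value. The component of $V^{-1}(\Sigma)$ through $0$ is a double cover of $\Sigma$ branched only at $0$. Hence there is a univalent $\phi$ on $\{y:y^2/2\in\Sigma\}$ with $V(\phi(y))=y^2/2$ and $\phi'(0)=1$. For regular $\theta$, polar coordinates give the integral \eqref{Z} over the contour $\phi(e^{i\theta/2}\R)$ as
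\begin{equation}\label{thimble}
Z_N^\theta(\hbar)=\frac{(\alpha z)^D}{\Gamma(D)}\int_0^{e^{i\theta}\infty}e^{-\alpha z\xi}\,\xi^{D-1}\bar J(\xi)\,d\xi\,.
\end{equation}
Here $\bar J(\xi)$ is the Vandermonde-weighted mean of $J_\phi(\sqrt{2\xi}\,e)$ over unit vectors $e\in\R^N$. It is holomorphic near $0$ and in a sector around the ray, with polynomial growth. By the classical theory \cite{Ba}, $Z_N^\theta$ and $\log Z_N^\theta$ are therefore the Borel sums of their expansions at \emph{fixed} $N$. They extend to a sector of opening greater than $\pi$.

\section{Borel Summation}\label{summation}

\begin{theorem}\label{main}
Let $\alpha>0$ and let $\theta$ be regular. There are $t_0,\delta,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] The Borel transform $B(t,\zeta)$ in \eqref{intro} continues holomorphically to $|t|<t_0$, $|\arg\zeta-\theta|<\delta$, and there $|B|\le Ce^{C|\zeta|}$. The Borel sum
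\[
F^\theta(t,\hbar)=z\int_0^{e^{i\theta}\infty}e^{-z\zeta}B(t,\zeta)\,d\zeta
\]
extends holomorphically to $|t|<t_0$ and
\[
\hbar\in\mathcal S=\{0<|\hbar|<t_0,\ |\arg\hbar-\theta|<\tfrac\pi2+\delta\}\,.
\]
\item[(ii)] For every integer $N\ge1$ and $\hbar\in\mathcal S$ with $|N\hbar|<t_0$,
\[
Z_N^\theta(\hbar)=\exp\big(\alpha z^2F^\theta(N\hbar,\hbar)\big)\,.
\]
\item[(iii)] Suppose that $V$ is real, that $0$ is its only real critical point, and that $|\theta|\le\pi/2$. If no critical value has argument strictly between $0$ and $\theta$, then for $\hbar>0$ the left side of \emph{(ii)} is the real integral \eqref{Z}.
\end{enumerate}
\end{theorem}

\noindent\emph{Remark:}
\begin{enumerate}
\item For $V$ as in (iii), every sufficiently small $\theta\ne0$ qualifies.
\item Regularity concerns a whole line. Eigenvalues account for one half of it and holes for the other. For $V=x^2/2+\kappa x^4/4$ with $\kappa>0$, the critical value $-1/4\kappa$ excludes $\theta=0$.
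\end{enumerate}

All the work lies in the following statement.

\begin{proposition}\label{key}
For suitable $t_0,\delta$ there is a bounded holomorphic function $F$ on $\{|t|<t_0\}\times\mathcal S$ such that
\[
\alpha z^2F(N\hbar,\hbar)=\log Z^\theta_N(\hbar)
\]
for all integers $N\ge1$, the logarithm tending to $0$ with $\hbar$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\mathcal S$ has opening greater than $\pi$, the function $F$ is the Laplace transform of
\[
\tilde B(t,\zeta)=\frac1{2\pi i}\int e^{z\zeta}F(t,1/z)\,\frac{dz}z\,.
\]
This is holomorphic and of exponential growth in a sector around $\theta$, uniformly in $t$ \cite{Ba}. We must show that $\tilde B=B$ for small $\zeta$.

Write $\tilde B-B=\sum_jt^jb_j(\zeta)$, so that $|b_j|\le Ct_2^{-j}$ for some $t_2>0$ by \eqref{series}. Multiplication by $\hbar$ corresponds to the integration operator $I=\int_0^\zeta$. For a positive integer $N$, the function $F(N\hbar,\hbar)$ is the Borel sum of its formal series. Hence $\sum_jN^jI^jb_j(\zeta)=0$.

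The left side is an entire function of $N$ of exponential type at most $|\zeta|/t_2$, which is less than $\pi$ for small $\zeta$. By Carlson's theorem \cite{Bo} it vanishes identically, so every $b_j=0$. After decreasing $t_0$ and $\delta$, this proves (i) and (ii).

For (iii), $\phi$ continues along each line $e^{i\psi/2}\R$ with $\psi$ between $0$ and $\theta$. It is injective there, by uniqueness of path lifting. For $\psi=0$ it maps $\R$ onto $\R$, and \eqref{thimble} is then \eqref{Z}. Now rotate the ray in \eqref{thimble}.
\end{proof}

Until the last paragraph of Section~\ref{general} we take $\alpha$ transcendental. The constants $c,C>0$ change from line to line, and are locally uniform in $\alpha\in(0,\infty)$.

\section{Eigenvalues and Holes}\label{gas}

Take $n$ \emph{eigenvalues} $w_a\in\R$ of charge $q_a=1$, and $m$ \emph{holes} $w_a\in i\R$ of charge $q_a=-1/\alpha$. Put $l=n+m$ and $p(f)=\sum q_af(w_a)$, so that $N=p(1)=n-m/\alpha$. We allow $m=0$ or $m\ge3$, and call the resulting values of $N$ \emph{nodes}. They are dense in $\R$, and each determines $(n,m)$. Let
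\[
\Delta=\prod_{a<b,\ q_a=q_b}|w_a-w_b|^{2\alpha q_a^2}\prod_{a<b,\ q_a\ne q_b}(w_a-w_b)^{-2}\,.
\]
Since $1-\alpha q_a^2=(1-\alpha)q_a$, formulas \eqref{ward} and \eqref{jac} keep their form.

We define $\I[F]=\int\Delta F\prod|dw_a|$ over the cross $|w_a|<1$. Here $F$ is a function of the $p_j$, holomorphic for $|w_a|<1$, which together with its derivatives decays faster than any power at the four ends. We also use the whole cross when $F$ is a polynomial times $e^{-p_2/2}$. For $m=0$ these are ordinary integrals. For $m\ge3$ two regularizations are needed at the origin.

First, where just one eigenvalue $x$ and one hole $y$ are near $0$, we read $(x-y)^{-2}$ as the distribution
\[
\mathsf d=\frac{q_x\partial_y-q_y\partial_x}{q_x+q_y}\;\frac1{x-y}\,.
\]

Second, order the moduli as $r_1\ge\dots\ge r_l$ and insert a factor $r_{l-2}^s$. Use the coordinates $u_1=r_1$ and $u_i=r_i/r_{i-1}$ for $2\le i\le l-2$, together with the last two positions divided by $r_{l-2}$. In each sector the integrand is $\prod_iu_i^{2D(Q_i)+s-1}$ times a function that continues holomorphically to small $u_i$. Here $Q_i$ is the total charge of particles $i,\dots,l$.

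For a cluster of $n'$ eigenvalues and $m'$ holes,
\[
2D(Q_i)\equiv\alpha n'(n'-1)+m'(m'-1)/\alpha\pmod{\mathbb Z}\,,
\]
which is not an integer when $n'+m'\ge3$. The replacement
\begin{equation}\label{loop}
\int_0^\varepsilon du_i\ \longrightarrow\ \big(e^{2\pi i(2D(Q_i)+s)}-1\big)^{-1}\oint_{|u_i|=\varepsilon}du_i
\end{equation}
therefore continues the integral holomorphically to $s=0$. The value there is $\I[F]$.

\begin{lemma}\label{loopeq}
$\I[\mathcal W_gF]=0$.
\end{lemma}

\begin{proof}
Let $\boldsymbol\delta$ be the Dirac mass at $x=y=0$. We have $(\partial_x+\partial_y)(x-y)^{-1}=2\pi\boldsymbol\delta$ and $(x-y)\mathsf d=(x-y)^{-1}$. Writing
\[
g(x)\partial_x+g(y)\partial_y=g(y)(\partial_x+\partial_y)+\nabla g\cdot(x-y)\partial_x\,,
\]
we obtain
\[
\big(g(x)\partial_x+g(y)\partial_y\big)\mathsf d=-2\,\nabla g\cdot\mathsf d+2\pi g(0)\,\frac{q_x\partial_y-q_y\partial_x}{q_x+q_y}\,\boldsymbol\delta\,.
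\]
The rest of the integrand depends on the pair only through the sums $q_xx^j+q_yy^j$, so the last term annihilates it.

For large $\Re s$ we may now integrate by parts. This gives the loop equation with one extra term, namely $s$ times the integral of $r_{l-2}^s\,\Delta F\,g(w_{l-2})/w_{l-2}$. That integral is again regular at $s=0$ by \eqref{loop}.
\end{proof}

The Gaussian integral $G_{n,m}=\I[e^{-p_2/2}]$ is computed in Appendix~\ref{gauss}:
\begin{equation}\label{G}
G_{n,m}=\alpha^{D(-m/\alpha)}\prod_{j=1}^m\frac{j\sqrt{2\pi}\,\Gamma(j/\alpha)}{\Gamma(1/\alpha)}\prod_{j=1}^n\frac{j\sqrt{2\pi}\,\Gamma(j\alpha-m)}{\Gamma(\alpha)}\,.
\end{equation}
We put $\langle F\rangle=\I[F]/G_{n,m}$.

Adding an eigenvalue multiplies $G$ by $\Gamma(\alpha N)$, where $N$ is the new charge, and adding a hole multiplies it by $\Gamma(-N)$. The remaining factors have modulus at least $c^{1+|N|}$. Add particles so that the charge stays bounded until one species is used up. Stirling's formula then gives
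\begin{equation}\label{Glow}
|G_{n,m}|\ge c^{\,l}\exp\big(\tfrac\alpha2N^2\log(1+|N|)-CN^2\big)\,.
\end{equation}

The denominators in \eqref{loop} may be tiny. We avoid them by moving $\alpha$ to a nearby complex value $\alpha'$. For a large integer $k$, consider the roots of all nonzero integer polynomials of degree at most $2$ with coefficients at most $Ck^2$. There are $O(k^6)$ roots, and the non-real ones have $|\Im|\ge ck^{-2}$. So there is a circle $\mathcal C_k$ about $\alpha$, of radius between $k^{-10}$ and $2k^{-10}$, which encloses only real roots and stays at distance $k^{-C}$ from all of them.

Let $l\le k$. If $F$ depends holomorphically on $\alpha'$, then $\langle F\rangle$ is meromorphic inside $\mathcal C_k$ with only real poles. The bound \eqref{Glow} persists on $\mathcal C_k$.

For a configuration on the cross, let $n_j$ count the particles with $\log\frac{|w_a|}{1-|w_a|}\in[j,j+1)$. Put $Y=\alpha\sum_{j\ge1}|p_j|^2/j$, computed with the real value $\alpha$.

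\begin{lemma}\label{coulomb}
For $m\ge3$, $l\le k$ and $\alpha'\in\mathcal C_k$,
\[
|\I[F]|\le k^{Cl}\sup_{w,w'}\ |F(w')|\;e^{-Y(w)-c\sum n_j^2}\prod_a(1-|w_a|)^{-C}\,.
\]
Here $w$ lies on the cross, and $w'$ arises from $w$ by moving particles within the disc of radius $2k^{-3}$ about $0$.
\end{lemma}

\begin{proof}
Take $\varepsilon=k^{-3}$. There are at most $k^{Cl}$ choices of sector and of segments or loops, and each denominator is at least $k^{-C}$. Replace every $u_i$ by $|u_i|$. If one of the last two ratios is below $\varepsilon$, move the particles concerned out to ratios of order $\varepsilon$. The integral over the smaller values is controlled by the value there, since it either converges at a positive power or pairs $\mathsf d$ with a holomorphic function on a bidisc.

These steps alter the cross factors $1-w_b/w_a$ only by $1+O(\varepsilon)$. It therefore suffices to bound $|\Delta|\prod|w_a|$ on real configurations with $\log(1/r_l)\le Cl\log k$.

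Smear each charge over the circle of radius $b_a=|w_a|(1-|w_a|)/10$ about $w_a$. Circles of opposite charges bound disjoint discs, so their interaction is unchanged. For like charges, smearing increases $\log|w_a-w_b|$, by subharmonicity. The smeared logarithms are $O(l\log k-\log(1-r_1))$, so we may replace $\alpha'$ by $\alpha$.

Let $\mathcal D$ be the energy of the smeared measure for the Green function of the unit disc. As $Y=-\alpha\sum_{a,b}q_aq_b\log|1-w_a\bar w_b|$, we get
\[
|\Delta|\prod|w_a|\le C^l\exp\Big(-Y-\alpha\mathcal D+(1-\alpha)\sum q_a\log|w_a|\Big)\prod(1-|w_a|)^{-C}\,.
\]

The square of the pairing of the smeared measure with a test function is at most $C\mathcal D$ times the Dirichlet integral of that function. A truncation of $\log|w|$ gives
\[
\Big|\sum q_a\log|w_a|\Big|^2\le C\mathcal D\,l\log k\,.
\]
Next, for each of the four rays and each $j$, take a nonnegative bump equal to $1$ on the circles centered in that cell and to $0$ on the circles of opposite charge. The bumps can be chosen with bounded Dirichlet integrals and bounded overlap. Weighting them by the signed particle numbers gives $\mathcal D\ge c\sum n_j^2$. The lemma follows.
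\end{proof}

\section{The Reference Model}\label{reference}

Fix a small $\delta>0$. Put $v=1-w^4$, $\eta=\operatorname{artanh}w^2$ and
\[
V_0(w)=\frac{\sinh\delta\eta}{2\delta}\,,\qquad vV_0'=w\,\sigma_0\,,\qquad\sigma_0=\cosh\delta\eta\,.
\]
The unit disc is $|\Im\eta|<\pi/4$. There
\[
|\arg\sigma_0|\le\pi\delta/4\,,\qquad\Re\sigma_0\ge\tfrac12\,,\qquad|\sigma_0|\asymp|v|^{-\delta/2}\asymp1+|V_0|\,.
\]
Also $V_0$ is positive on the real arms of the cross and negative on the imaginary arms. For $f$ holomorphic in the disc with $f(0)=0$, let
\[
\|f\|_*=\sup|v|^{1+\delta/4}|f'|\,.
\]
If $\Re a>0$ and $\|f\|_*<\infty$, the potential $U=aV_0+f$ gives an allowed integrand $e^{-\alpha p(U)}$.

Fix a large $C_0$. We call $(U,N)$ \emph{admissible at scale $\rho$} if $\rho$ is large and
\[
\Re\frac{vU'}w\ge\rho\quad(\tfrac12\le|w|<1)\,,\qquad|U|\le\frac{C_0\rho}{1-|w|}\,,\qquad|N|,\ |U'(0)|\le c_0\rho\,.
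\]
The constant $c_0$ is small, depending on $C_0$. These conditions are convex, and $2\rho V_0$ satisfies them.

A \emph{planar solution} of mass $N$ is a linear functional $\pp$ with $\pp(1)=N$ and
\[
(\pp\otimes\pp)(\nabla g)=\pp(U'g)\quad\text{for all }g\,.
\]
With $U'=\sum U_jw^j$ and $\pp_j=\pp(w^j)$, this reads
\begin{equation}\label{planar}
U_1\pp_{j+1}=\sum_{i+i'=j-1}\pp_i\pp_{i'}-U_0\pp_j-\sum_{i\ge2}U_i\pp_{j+i}\,.
\end{equation}
Admissibility gives $\Re U_1\ge\rho$ and $|U_i|\le C2^i\rho$. Choose $r_0\le\frac18$ small, and then $c_0$ small. In the norm $\sum|\pp_j|r_0^{-j}$, equation \eqref{planar} is a contraction on the ball of radius $r_0^2\rho/8$. Its fixed point has norm at most $2|N|$ and is holomorphic in the data. If $U_0=0$, the terms with $j\ge1$ have total norm $O(|N|^2/\rho)$.

Put $\nu=p-\pp$ and $\nu_j=\nu(w^j)$, so that $\nu_0=0$. Give $\mathbb C[\nu_1,\nu_2,\dots]$ the scalar product in which $\|1\|=1$ and the adjoint of $\nu_j$ is $a_j=\frac j\alpha\,\partial/\partial\nu_j$. The degree operator is $P=\alpha\sum\nu_ja_j$. Let
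\[
|F|^2=(F,\mu(P)F)\,,\qquad\mu(d)=\int_{1/2}^1r^{2d}(1-r)^9dr\asymp(1+d)^{-10}\,.
\]

\begin{lemma}\label{functional}
For admissible $(U,N)$ there is a linear functional $E$, holomorphic in $(U,N)$, such that $E1=1$ and
\[
|EF|\le C\,|N|\,\rho^{-1}|F|
\]
whenever $F$ has no constant term. At nodes, $\langle Fe^{-\alpha p(U)}\rangle=EF\cdot\langle e^{-\alpha p(U)}\rangle$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{loopeq} with $g=f_j=vw^{j-1}$ to $e^{-\alpha p(U)}a_jF$, sum over $j\ge1$, and substitute $p=\pp+\nu$. The planar equation removes the terms quadratic in $\pp$. We obtain $\langle e^{-\alpha p(U)}HF\rangle=0$, where $H=H_1-H_2-H_3$ and
\begin{align*}
H_1&=\alpha\sum\sigma_{[i-j]}\,\nu_ia_j\,,\qquad
\sum_i\sigma_{[i]}w^i=\sigma(w)=\frac vw\Big(U'-2\sum_{j\ge0}\pp_jw^{-j-1}\Big)\,,\\
H_2&=(1-\alpha)\sum\pp(f_j')\,a_j+\alpha\sum\pp(vw^{i+j-2})\,a_ia_j\,,\\
H_3&=\sum_sv_s\Big[\alpha\!\!\sum_{i+i'=j+s}\!\!\nu_i\nu_{i'}a_j+\alpha\!\!\sum_{i=j+j'+s}\!\!\nu_ia_ja_{j'}
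+(1-\alpha)\!\sum_{i=j+s}\!(i+1)\,\nu_ia_j\Big]\,.
\end{align*}
Here $v=\sum v_sw^{s+2}$, and the indices of $\nu$ and $a$ are positive.

Let $\frac12\le r<1$ and $|F|_r=\|P^{1/2}r^PF\|$. Conjugation by $r^P$ turns the Toeplitz symbol of $H_1$ into $\sigma(rw)$. The coefficients of $H_2$ decay geometrically. So, for $F$ without constant term,
\begin{equation}\label{form}
\Re\big(r^PF,\,r^P(H_1-H_2)F\big)\ge(\rho-C|N|)\,|F|_r^2\,.
\end{equation}

By Cauchy--Schwarz, $H_3$ has norm $O(d^2)$ on degree $d$. If $i+1$ is replaced by $(i+j)/2$, the bracket with index $s$ becomes adjoint to the bracket with index $-s$. Since $v_{-2}=1$ and $v_2=-1$, the operator $H_3$ is skew-adjoint up to a term of norm $O(d)$. It shifts the degree by $\pm2$, and $\mu(d\pm2)/\mu(d)=1+O(1/d)$. Hence
\[
|\Re(\mu F,H_3F)|\le C\,(\mu F,PF)\,.
\]
Integrating \eqref{form} against $(1-r)^9dr$ now gives $\Re(\mu F,HF)\ge\frac\rho2|F|^2$.

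The compression $H_M$ of $H$ to degrees $1,\dots,M$ therefore has an inverse of norm at most $2/\rho$. Let $b(F)$ be the constant term of $H_2F$, so that $|b(F)|\le C|N||F|$. Put $E^M=b\,H_M^{-1}$ and $E^M1=1$. These functionals are holomorphic and obey the stated bound. We let $E$ be their limit along one fixed free ultrafilter; it is holomorphic by Montel's theorem.

At a node, evaluation at a configuration of radius $r\ge\frac12$ has norm $O(d^Cr^d)$ on degree $d$. The weight decays faster than any power of $1-r$. So the functional $\langle\,\cdot\;e^{-\alpha p(U)}\rangle$ has norm $O(d^{-\infty})$ on degree $d$. It thus satisfies the equation defining $E^M$ with an error tending to $0$, and the bound on $H_M^{-1}$ gives the last assertion.
\end{proof}

The lemma applies to $\nu(f)$ when $f=O((1-|w|)^{-1})$, and to $(\nu\otimes\nu)(\nabla g)$ when $g$ is bounded. We now recover the partition function. From here on $|\arg z|<\frac\pi2-\delta$ and $|z|$ is large, so that $\Re(z\sigma_0)\ge c|z\sigma_0|$.

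\begin{lemma}\label{partition}
There is a holomorphic function $\Z(N,f)$ of $(N,f,z)$, entire in $(N,f)$, which equals $(\alpha z)^D\langle e^{-\alpha p(zV_0+f)}\rangle$ at nodes. With $R=|z|+|N|+\|f\|_*$,
\begin{equation}\label{crude}
|\Z(N,f)|\le\exp\big(CR^4|z|^{-2}\log(2R/|z|)\big)\,.
\end{equation}
If $|N|,\|f\|_*\le c|z|$, then $\Z\ne0$ and $\log\Z=O\big((1+|N|)(1+|N|+\|f\|_*)\big)$. In that range the derivative of $\log\Z$ along $f_1$ is
\[
-\alpha\,\pp(f_1)+O(|N|\,\|f_1\|_*/|z|)\,,
\]
where $\pp$ is the planar solution for $zV_0+f$.
\end{lemma}

\begin{proof}
The function $g=2V_0/V_0'$ is bounded, with $g'(0)=1$. At a node, its loop equation for $U=aV_0$ gives
\begin{multline*}
a\partial_a\log\big((\alpha a)^D\langle e^{-\alpha ap(V_0)}\rangle\big)\\
=-\tfrac12E\big[\alpha(p\otimes p)(\nabla g-1)+(1-\alpha)p(g'-1)\big]\,.
\end{multline*}
The right side is holomorphic in $N$ and is $O((1+|N|)^3/|a|)$. The quantity under the logarithm tends to $1$ as $a\to\infty$, by rescaling $u_1$. Integration along the ray from infinity extends it holomorphically in $N$, with logarithm $O((1+|N|)^2)$.

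Along a segment of admissible potentials, the logarithmic derivative is $-\alpha E\,p(\dot U)$. Starting from $zV_0$, this proves the statements about small $N$ and $f$. Starting from $2\rho V_0$, it extends $(\alpha\rho)^D\langle e^{-\alpha p(U)}\rangle$ to all admissible $(U,N)$, with logarithm $O(\rho^2)$.

For general $(N,f)$, take $\rho=C_1R^2/|z|$ with $C_1$ large. Add to $zV_0+f$ the potential $U_*$ defined by
\[
U_*'=\frac{4\rho w}{1-sw^4}\,,\qquad U_*(0)=0\,,\qquad1-s=c\,(|z|/\rho)^{2/\delta}\,.
\]
The real part of $v(zV_0'+f')/w$ is at least $c|z\sigma_0|-CR^2/|z|$. That of $vU_*'/w$ is positive, and it is at least $2\rho$ unless $|v|\le3(1-s)$. In the latter region $c|z\sigma_0|\ge2\rho$. So $U=zV_0+f+U_*$ is admissible at scale $\rho$, and we may define
\[
\Z=(\alpha z)^D\,\langle e^{-\alpha p(U)}\rangle\;E\,e^{\alpha p(U_*)}\,.
\]
If $U_*=\sum c_jw^j$, then
\[
\|e^{\alpha\nu(U_*)}\|=\exp\Big(\frac\alpha2\sum j|c_j|^2\Big)\le\exp\Big(C\rho^2\log\frac{2}{1-s}\Big)\,,
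\]
which gives \eqref{crude}. Different choices agree at the nodes, and hence everywhere.
\end{proof}

\section{General Potentials}\label{general}

We now prove Proposition~\ref{key}. Choose $\delta$ so that no nonzero critical value has argument within $4\delta$ of $\theta$ or $\theta+\pi$. Let $|\theta'-\theta|\le2\delta$, and take $\omega$ large with argument $-\theta'$. Replace $V(x)$ by $\omega V(x/\sqrt\omega)$ and $z$ by $z/\omega$. The sector $|\arg z|<\frac\pi2-\delta$ then corresponds to $|\arg\hbar-\theta'|<\frac\pi2-\delta$ in the original variable.

The slit plane $\Omega=\{w:w^4\notin[1,\infty)\}$ is the region $|\Im\eta|<\pi/2$. The map $V_0$ covers twice a domain lying in the union of a disc and the double sector $|\arg(\pm\xi)|<2\delta$. This domain now contains no nonzero critical value. So there is a univalent $x(w)$ on $\Omega$ with $V(x(w))=V_0(w)$ and $x'(0)=1$. Put
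\[
\ell=\log\frac xw\,,\qquad h=(1-\alpha)\log x'\,,\qquad K^\circ(w,w')=K(w,w')-\ell(w)-\ell(w')\,.
\]

We use two facts about univalent functions \cite{Du}. The first is Grunsky's inequality. On the unit disc it gives
\begin{equation}\label{grunsky}
|(\nu\otimes\nu)(K^\circ)|\le\sum_{j\ge1}|\nu_j|^2/j\,.
\end{equation}
The second is that the distortion theorems and Grunsky's inequality, applied on $\Omega$, bound $\ell$, $h$ and $K^\circ$ by $C\log(2+1/|v|)$ in each variable, throughout $|\Im\eta|\le\pi/3$. In particular $\|\ell\|_*$ and $\|h\|_*$ are finite.

The boundary $\Gamma$ of this region leaves the unit circle transversally at $\pm1,\pm i$. Cauchy's formula gives
\begin{equation}\label{nuclear}
K^\circ(w,w')=\oint_\Gamma\oint_\Gamma K^\circ(a,b)\,e_a(w)\,e_b(w')\,\frac{da\,db}{(2\pi i)^2}\,,\qquad e_a(w)=\frac1{a-w}-\frac1a\,.
\end{equation}
Since $\|e_a\|_*\le C|v(a)|^{\delta/4-1}$, this integral converges absolutely in the norms $\|\cdot\|_*$.

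Fix $N_0=tz$ with $|t|<t_0$. Let $\pp$ be the planar solution of mass $N_0$ for $zV$, constructed on a very small disc and pulled back to the variable $w$. Put $\nu=p-\pp$ and
\[
f_N=-2N\ell-2\,\pp_{w'}\big(K^\circ(\cdot,w')\big)\,,\qquad\K=\alpha\,(\nu\otimes\nu)(K^\circ)\,.
\]
When $N=N_0$, the functional $\pp$ is the planar solution for $zV_0+f_N$. This follows from uniqueness and the identity
\[
\frac{gx'(w)-gx'(w')}{x(w)-x(w')}=\nabla g+\big(g(w)\partial_w+g(w')\partial_{w'}\big)K\,.
\]
At every node $N$, formula \eqref{jac} gives
\begin{gather}
(\alpha z)^D\big\langle J_x\,e^{-\alpha zp(V_0)}\big\rangle=e^{-\alpha(\pp\otimes\pp)(K^\circ)}\sum_{k\ge0}T_k(N)\,,\label{sum}\\
T_k(N)=(\alpha z)^D\Big\langle\frac{\K^k}{k!}\,e^{p(h)-\alpha p(zV_0+f_N)}\Big\rangle\,.\notag
\end{gather}

By \eqref{nuclear}, $T_k$ is an integral of derivatives of order $2k$, at $f=0$, of
\[
\Phi(f)=e^{-\pp(f)}\,\Z\big(N,f_N-(h+f)/\alpha\big)\,.
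\]
This defines $T_k$ as an entire function of $N$, holomorphic in $N_0$ and $z$. Cauchy's estimate on a polydisc gives, for every $\varrho>0$,
\begin{equation}\label{cauchy}
|T_k(N)|\le(Ck/\varrho^2)^k\sup_{\|f\|_*\le\varrho}|\Phi(f)|\,.
\end{equation}

\begin{lemma}\label{small}
There is $c_1>0$ such that, if $t_0$ is small, $|T_k(N_0)|\le5^{-k}|T_0(N_0)|$ for $k\le k_0=c_1|z|^2$. Moreover $\log T_0(N_0)=O((1+|N_0|)^2)$.
\end{lemma}

\begin{proof}
Set $N=N_0$ and consider
\[
\Psi(f)=\log\frac{e^{-\pp(f)}\Z(N,f_N-f/\alpha)}{\Z(N,f_N)}\,.
\]
By Lemma~\ref{partition}, $\Psi=O(|Nz|)$ on $\|f\|_*\le c|z|$, and its derivative at $0$ is $O(|t|)$. Schwarz's lemma gives $|\Psi(f)|\le C|t|(\|f\|_*+\|f\|_*^2)$. Hence
\[
|\Phi(f)/\Phi(0)|\le\exp\big(C|t|(1+\|f\|_*^2)\big)\,.
\]
Take $\varrho^2=10Ck$ in \eqref{cauchy}. This is allowed for $k\le c_1|z|^2$. The last assertion is contained in Lemma~\ref{partition}.
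\end{proof}

\begin{lemma}\label{large}
If $t_0$ is small and $|z|$ is large, then for $k=\lambda k_0$ with $\lambda\ge1$,
\[
|T_k(N_0)|\le\exp\big(-c|z|^2\lambda^{9/10}\big)\,,
\]
with $c$ independent of $t_0$.
\end{lemma}

\begin{proof}
Put $A=|z|\lambda^{1/4}$. By \eqref{crude} and \eqref{cauchy} with $\varrho=|z|$,
\begin{equation}\label{rough}
|T_k(N)|\le e^\Lambda\quad\text{for }|N|\le A\,,\qquad\Lambda=C|z|^2\lambda\log2\lambda\,.
\end{equation}
This also holds for all transcendental real $\alpha'$ near $\alpha$.

Let $J=\lceil\tau A\rceil$ and $L=\lceil\Lambda/J\rceil$. We choose the small constant $\tau$ first, then $t_0\le\tau$, and finally the lower bound on $|z|$. Let $m$ run over $L$ consecutive integers starting at $\lceil\alpha(J+2)\rceil+3$. We use the nodes
\[
N_{jm}=j+\epsilon_m\,,\qquad|j|\le J\,,\qquad\epsilon_m=\lceil m/\alpha\rceil-m/\alpha'\,.
\]
Their particle numbers satisfy $l\le C(J+L)\le C_\tau|z|\lambda^{3/4}\log2\lambda\le k$.

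\smallskip
\emph{The values at the nodes.} Let $\alpha'\in\mathcal C_k$. For a configuration on the cross put
\[
\E=\sum_jn_j^2+|z|\sum_a|V_0(w_a)|\,,\qquad S=\sum_a|w_a|\log\frac e{1-|w_a|}\,.
\]
For $j_0\ge1$, the cells $j\le j_0$ contribute at most $Cj_0^{3/2}\E^{1/2}$ to $S$. The others contribute at most $Ce^{-\delta j_0/4}\E/|z|$. Taking $j_0=C\log(2+\E/|z|^2)$ gives
\begin{equation}\label{SE}
S^2\le C\E\,(1+\E/|z|^2)^{1/9}\,.
\end{equation}

Apply Lemma~\ref{coulomb} to $T_k(N_{jm})$. The real part of $\alpha'zp(V_0)$ is at least $c|z|\sum|V_0(w_a)|$, and half of this absorbs the factors $(1-|w_a|)^{-C}$. The terms $p(h)$ and $p(f_N)$ are $O(JS)$. Passing from $w$ to $w'$ changes these exponents by $O(1)$.

By \eqref{grunsky}, $|\K|\le Y'$, where $\sqrt{Y'}=\sqrt Y+CJ+Ck^{-10}S$. Since $\sqrt Y\le CS$,
\[
Y'\le Y+CJS+CJ^2+Ck^{-10}S^2\,,
\]
and the last term is absorbed by $\E$. Finally, \eqref{Glow} bounds $|(\alpha'z)^D/G_{n,m}|$ by $k^{Cl}e^{CJ(J+|z|)}$. Altogether,
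\[
|T_k(N_{jm})|\le k^{Cl}\,e^{CJ(J+|z|)}\sup\ e^{-c\E+CJS}\;e^{-Y'}\frac{Y'^k}{k!}\,.
\]

By \eqref{SE} and Young's inequality, $CJS\le\frac c2\E+C\tau|z|^2\lambda^{9/16}$. If $Y'\le k/10$, the last factor is at most $e^{-k}$. Otherwise that factor is at most $1$ and $S\ge c\sqrt k$, so \eqref{SE} forces $\E\ge c|z|^2\lambda^{9/10}$. For small $\tau$ and large $|z|$ we conclude that
\begin{equation}\label{nodebound}
|T_k(N_{jm})|\le\exp\big(-c|z|^2\lambda^{9/10}\big)\qquad(\alpha'\in\mathcal C_k)\,.
\end{equation}

\smallskip
\emph{Interpolation.} Let $\Pi(\alpha')$ be the value at $N_0$ of the Lagrange polynomial through these nodes and values. It is meromorphic inside $\mathcal C_k$, with only real poles.

For real transcendental $\alpha'$, use Hermite's remainder formula on $|N|=A$. With \eqref{rough} and $A\ge20J$, it gives
\begin{equation}\label{remainder}
|T_k(N_0)-\Pi(\alpha')|\le2e^{\Lambda-2JL}\le2e^{-\Lambda}\,.
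\end{equation}
Thus $\Pi$ is bounded on a dense set of real points. So it has no poles, and $|\Pi(\alpha)|\le\max_{\mathcal C_k}|\Pi|$.

The node polynomial is $\prod_m\varpi(N-\epsilon_m)$, where $\varpi(x)=\prod_{|i|\le J}(x-i)$. We have $|\varpi(x)|\le J!^2e^{\pi|x|}$ and $|\varpi'(j)|=(J+j)!\,(J-j)!\ge J!^2$. On $\mathcal C_k$ the differences $\epsilon_m-\epsilon_{m'}$ are bounded and at distance at least $k^{-C}$ from the integers. Hence $|\varpi(j+\epsilon_m-\epsilon_{m'})|\ge J!^2k^{-C}$ for $m\ne m'$.

Each Lagrange basis polynomial is therefore at most $(k^Ce^{\pi|N_0|})^L$ at $N_0$. The logarithm of this bound is at most
\[
C_\tau\big(t_0|z|^2+|z|\log k\big)\lambda^{3/4}\log2\lambda\,.
\]
For small $t_0$ and large $|z|$, this is less than half the exponent in \eqref{nodebound}. The lemma follows from \eqref{nodebound} and \eqref{remainder}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
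Define $Z(N,z)$ by the right side of \eqref{sum} with $N_0=N$, for $|N|<t_0|z|$. By Lemma~\ref{large} the series converges locally uniformly, and the terms with $k>k_0$ total at most $e^{-c|z|^2}$. By Lemma~\ref{small}, for small $t_0$,
\[
\Big|\sum_{k\ge1}T_k\Big|\le\tfrac12|T_0|\,.
\]
So $Z$ is holomorphic and nowhere zero, with $\log Z=O((1+|N|)^2)$. We take the branch that vanishes at $N=0$. Then $F=\hbar^2\alpha^{-1}\log Z$ is bounded.

At nodes, $Z$ is the left side of \eqref{sum}. For a positive integer $N$, the substitution $y=\sqrt{2V_0(w)}$ identifies it with $Z_N^\theta$. At every node it tends to $1$ as $z\to\infty$. Vitali's theorem then shows that $\log Z\to0$ at fixed $N$.

We next check independence of $\omega$, with the original $z$ held fixed. The map $x$ depends on $\omega$ through $x=\sqrt\omega\,\phi(\sqrt{2V_0/\omega})$. Thus $\omega\partial_\omega x=\frac12(x-gx')$, with $g=2V_0/V_0'$. The first term contributes $D$ to $\omega\partial_\omega\log J_x$, which cancels the derivative of the prefactor. What remains of the derivative of the left side of \eqref{sum} is proportional to
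\[
\big\langle\mathcal W_g\big(J_xe^{-\alpha zp(V_0)/\omega}\big)\big\rangle=0\,.
\]
The nodes are dense, so the functions built for $\theta'=\theta\pm2\delta$ agree on their common domain. Together they cover $\mathcal S$.

Finally, let $\alpha>0$ be arbitrary and approximate it by transcendental numbers. All bounds were locally uniform in $\alpha$, so Montel's theorem provides a limit $F$. The identity at integer $N$ passes to the limit, because \eqref{thimble} is continuous in $\alpha$.
\end{proof}

\section{Duality}\label{duality}

The loop equations for the weight $e^{-\alpha zp(V)}$ are invariant under
\[
\alpha\to1/\alpha\,,\qquad p\to-\alpha p\,,\qquad z\to-\alpha z\,.
\]
They determine the formal series, so $F_n^{(\alpha)}=(-1/\alpha)^nF_n^{(1/\alpha)}$. This is the known formal duality, due to \cite{MW} for $\alpha=2$. It says that $B^{(1/\alpha)}(t,\zeta)=B^{(\alpha)}(t,-\alpha\zeta)$. By Theorem~\ref{main}, the dual integrals are Laplace transforms of one function along opposite rays. When all critical values are real, more is true.

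\begin{corollary}\label{dual}
Let $V$ be real, with $0$ as its only real critical point and with all critical values real. An example is $x^2/2+\kappa x^4/4$ with $\kappa>0$. For small $t>0$, the function
\[
\mathcal L(\mathcal N)=\alpha\,\mathcal N^2t^{-2}\,F^{\pi/2}(t,t/\mathcal N)
\]
is holomorphic for $|\mathcal N|>t/t_0$ and $-\pi-\delta<\arg\mathcal N<\delta$. For every integer $N\ge1$ the real integrals \eqref{Z} satisfy
\[
Z_N^{(\alpha)}(t/N)=e^{\mathcal L(N)}\,,\qquad Z_N^{(1/\alpha)}(t/N)=e^{\mathcal L(-N/\alpha)}\,.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to $\alpha$ with $\theta=\pi/2$, and to $1/\alpha$ with $\theta=-\pi/2$. The two sums are related by $\hbar\to-\alpha\hbar$.
\end{proof}

For $\alpha=\frac12$, one holomorphic function gives the orthogonal integral at $\mathcal N=N$ and the symplectic integral at $\mathcal N=-2N$. The minus sign in \cite{MW} is thus realized by a half turn in the complex plane of matrix sizes. The odd negative integers supply a symplectic free energy of half-integer size, canonically determined by the graphical expansion.

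\section{Conclusions}

We have obtained the following for all $\beta>0$ and all polynomial potentials at weak coupling.
\begin{itemize}
\item The genus expansion is Borel summable off the lines through the nonzero critical values.
\item Its sum is the integral at each finite $N$, with no instanton correction.
\item The duality $\beta\to4/\beta$ holds for the sums as well as for the series.
\end{itemize}
Our value of $t_0$ is not optimal, and we have not treated finite coupling or several cuts. Nor have we computed the jumps across the excluded directions. The gas of Section~\ref{gas} suggests that they are sums over eigenvalues and holes placed at the other critical points.

\appendix

\section{The Gaussian Normalization}\label{gauss}

For $m=0$ or $n=0$, formula \eqref{G} is Mehta's integral. It remains to compute $G_{n,m}/G_{n-1,m}$ for $m\ge3$.

By Lemma~\ref{loopeq}, $\I[Fe^{-p_2/2}]$ satisfies the recursion for Gaussian moments. It therefore equals $G_{n,m}\mathbb E_NF$, where $\mathbb E_NF$ is the Gaussian average, a polynomial in $N$. Let $\mathsf h_k$ be the coefficient of $u^k$ in $\prod(1-uw_a)^{-\alpha q_a}$.

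In the tridiagonal model \cite{DE}, the first diagonal entry is a standard normal variable. It is also the mean of the eigenvalues with Dirichlet$(\alpha)$ weights independent of them. So, for even $k$,
\[
\mathbb E_N\mathsf h_k=\frac{(\alpha N)_k}{k!}\,(k-1)!!\ \sim\ \frac{k^{\alpha N-1}}{\Gamma(\alpha N)}\,\frac{2^{k/2}\,\Gamma(\frac{k+1}2)}{\sqrt\pi}\,.
\]

On the other hand, integrating over $r_1$ replaces $\mathsf h_ke^{-p_2/2}$ by
\[
2^{D+k/2-1}\,\Gamma(D+\tfrac k2)\;\mathsf h_k(\hat w)\;p_2(\hat w)^{-D-k/2}\,,\qquad\hat w=w/r_1\,.
\]
Holes enter the generating function polynomially, so $|\mathsf h_k|$ is at most $k^C$ times the $k$-th power of the largest modulus of an eigenvalue. Fix $\varepsilon$ small in \eqref{loop}. The last two factors are then exponentially small unless the outermost particle is an eigenvalue and $|u_2|\le\varepsilon$. There are $2n$ choices of that eigenvalue and its sign.

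In this region, Darboux's method gives
\[
\mathsf h_k(\hat w)=\frac{k^{\alpha-1}}{\Gamma(\alpha)}\big(1+O(u_2)+o(1)\big)\,.
\]
Also $p_2(\hat w)=1+u_2^2P'$ with $\Re P'\ge c$. Shrink the $u_2$ loop to radius $k^{-1/2}$ and rescale $u_2$ by $k^{-1/2}$. By dominated convergence, the remaining integral is asymptotic to $k^{-D(N-1)}G_{n-1,m}$.

Since $D(N)-D(N-1)=\frac12+\alpha(N-1)$, comparison of the two evaluations gives
\[
G_{n,m}=n\sqrt{2\pi}\,\frac{\Gamma(\alpha N)}{\Gamma(\alpha)}\,G_{n-1,m}\,.
\]

\section{Growth of the Coefficients}\label{gevrey}

We prove \eqref{series}. Rescale so that $|V'/x-1|\le\frac14$ on the unit disc. The planar solution for $zV$ is $z\,\mathfrak m(t)$, where $\mathfrak m$ is holomorphic for small $t$. Iteration of \eqref{planar} shows that $\mathfrak m_j=O(t^{1+j/2})$.

Use the operator in the proof of Lemma~\ref{functional}, now with $v=1$. Its compression is $zH_0-H_3$, and $b=zb_0$, where $H_0$ and $b_0$ depend holomorphically on $t$ alone. Thus
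\[
E^M=\sum_{n\ge0}\hbar^n\,b_0\,(H_0^{-1}H_3)^nH_0^{-1}\,.
\]
The argument for \eqref{form} gives $|H_0^{-1}F|_r\le2\|P^{-1/2}r^PF\|$. Since $H_3$ has norm $O(d^2)$ on degree $d$,
\[
|H_0^{-1}H_3F|_{r'}\le\frac C{r-r'}\,|F|_r\qquad(\tfrac12\le r'<r\le\tfrac34)\,.
\]
With $n$ equal steps, the coefficient of $\hbar^n$ in $E^M\nu(V)$ is at most $C^{n+1}n!$, uniformly in $M$ and small $t$.

The formal expectation $E$ satisfies the untruncated equation, and at fixed $N$ it is $O(\hbar^{d/2})$ on degree $d$. So $E-E^M=O(\hbar^{M/2})$, and the Taylor coefficients of $E^M$ in $(t,\hbar)$ stabilize to those of $E$. The same bound therefore holds for $\hbar E\,p(V)=\mathfrak m(V)+\hbar E\,\nu(V)$.

Differentiating \eqref{Z} at fixed $N$ gives
\[
(t\partial_t+\hbar\partial_\hbar-2)\sum_nF_n(t)\hbar^n=\hbar E\,p(V)-\frac{t^2}2-\frac{1-\alpha}{2\alpha}\,t\hbar\,.
\]
Only monomials of total degree at least $3$ occur, because $\log Z_N=O(\hbar)$ at fixed $N$. Dividing each by its degree minus $2$ preserves the bound, after decreasing $t_1$.

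\end{document}
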